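\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}

\begin{document}
\title{Counting the Minimum-Genus Embeddings\\ of Complete Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We determine the rate of growth of the number of minimum-genus embeddings of the complete graph $K_n$. There are $((1+o(1))n/e^2)^{n^2/3}$ orientable embeddings and $((1+o(1))\sqrt2\,n/e^2)^{n^2/3}$ nonorientable ones. In particular, these formulas count the triangular embeddings of $K_n$ whenever Euler's formula permits them. Earlier lower bounds had the form $n^{an^2}$ for a small constant $a$, and held only for restricted values of $n$. We choose almost all of the faces at random, and then remove the pinch points of the resulting surface with a network of switches, each with the structure of the smallest $xyz$ graph, the cube.
\end{abstract}

\section{Introduction}

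Take a collection of triangles on $n$ labeled points, with every pair of points in exactly two triangles, and glue the triangles along their shared edges. The result is a closed surface, except that it may be pinched: the triangles around a point may form several rings rather than one. If there are no pinches, we have a \emph{triangular embedding} of $K_n$. For example, the fourteen triangles $\{i,i+1,i+3\}$ and $\{i,i+2,i+3\}$ modulo seven embed $K_7$ on the torus.

By the Map Color Theorem of Ringel and Youngs~\cite{Rin}, for $n\ge 8$ the simplest orientable surface containing $K_n$ has $\lceil (n-3)(n-4)/12\rceil$ handles, and the simplest nonorientable one has $\lceil (n-3)(n-4)/6\rceil$ crosscaps. The embeddings are triangular exactly when no rounding occurs. Let $M^+(n)$ and $M^-(n)$ be the numbers of cellular embeddings of $K_n$ on these two surfaces, where embeddings with the same facial walks are considered equal. Counting up to isomorphism would change these numbers by a factor of at most $n!$, which does not affect our results. The problem of estimating them draws on three lines of work.

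\begin{itemize}
\item In topological graph theory, it is the natural sequel to the Map Color Theorem; see the survey of Grannell and Griggs~\cite{GG07}. Korzhik and Voss~\cite{KV01,KV02,KV04} used current graphs to construct $2^{\Omega(n)}$ embeddings. Bonnington, Grannell, Griggs, and \v{S}ir\'a\v{n}~\cite{BGGS} found $2^{n^2/54-O(n)}$ orientable ones for $n\equiv 7,19\pmod{36}$. Grannell and Griggs~\cite{GG08} and Grannell and Knor~\cite{GK10,GK12} reached $n^{an^2}$, for small constants $a>0$ and special infinite families of $n$. A simple upper bound is $n^{n^2/3}$, and the correct exponent has remained open.

\item In design theory, the corresponding problem with pinches allowed has been solved. Linial and Luria~\cite{LL} bounded the number of Steiner triple systems from above. Keevash~\cite{Kee18} matched their bound, and also counted the systems that cover each pair twice. These results say nothing about surfaces, because the absence of a pinch is a connectivity condition on all $n-1$ triangles at a point.

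\item In graph drawing, Eppstein~\cite{Epp} studied \emph{$xyz$ graphs}, defined by point sets that meet each axis-parallel line in zero or two points. He showed that this local condition already produces a surface, whose faces are the cycles that appear in the axis-parallel planes, and he controlled these cycles with double covers and with gadgets that can be flipped between two states. Writing each triangle of an embedding of $K_n$ in all six orders gives an $xyz$ graph, whose cycles in the plane $x=v$ doubly cover the ring of triangles around $v$. Point sets with two points per line also arise in counting the vertices of the tristochastic polytope~\cite{LLT}.
\end{itemize}

\section{New results}

\begin{itemize}
\item We prove that, for a constant $c>0$ and all sufficiently large $n$,
\[
M^+(n)=\Bigl(\frac{n}{e^2}\Bigr)^{n^2/3}e^{O(n^{2-c})},\qquad
M^-(n)=\Bigl(\frac{\sqrt2\,n}{e^2}\Bigr)^{n^2/3}e^{O(n^{2-c})}.
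\]
This determines both the exponent and the constant in the base, for every residue class of $n$.
\item We deduce that, when $K_n$ has triangular embeddings of both kinds, the fraction that are orientable is $2^{-n^2/6+o(n^2)}$.
\item We show that almost every minimum-genus embedding of $K_n$, of either kind, has no symmetry.
\end{itemize}

Our approach resembles Eppstein's in its use of gadgets and double covers. We first satisfy the local condition on edges, read off the cycles that result, and then alter those cycles by flipping gadgets. The difficulty is that a flip that merges two cycles at one vertex also disturbs five other vertices. We route all the disturbances at each vertex through a double cover of a path, where they cancel in pairs.

Several ingredients are borrowed. Setting aside a flexible structure in advance is the absorbing method~\cite{RRS}, and K\"uhn and Osthus~\cite{KO} used reserved switches to merge cycles in Hamilton decompositions. Counting random partial solutions and then completing them is the strategy of Keevash~\cite{Kee18}. Apart from standard facts about entropy and concentration, the only result we use without proof is Theorem~\ref{thm:keevash}.

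\section{Packings and links}

Throughout, $n$ is sufficiently large, $V=\{1,\dots,n\}$, $m=\binom n2$, and logarithms are natural. We treat two cases in parallel, with the following parameters:
\[
\begin{array}{lll}
\text{the \emph{oriented} case:}\quad & \chi=2-2\lceil (n-3)(n-4)/12\rceil,\quad & \kappa=1;\\[2pt]
\text{the \emph{unoriented} case:}\quad & \chi=2-\lceil (n-3)(n-4)/6\rceil, & \kappa=4.
\end{array}
\]
Let $t=3(n-\chi)-m$, so that $0\le t\le5$ and $2m-t$ is divisible by three. By Euler's formula, a cellular embedding of $K_n$ has Euler characteristic $\chi$ if and only if its face lengths satisfy $\sum_f(|f|-3)=t$.

Each edge $uv$ has two \emph{sides}, which we name by the arcs $u\to v$ and $v\to u$. A set of sides is \emph{balanced} if as many of them enter each vertex as leave it. A \emph{polygon} is a cycle of $K_n$ together with a choice of one side of each of its edges. It is \emph{directed} if the chosen sides form a directed cycle. In the oriented case we allow only directed polygons, and in the unoriented case we allow all of them. A \emph{triangle} is an allowed polygon of length three. Thus each side belongs to $\kappa(n-2)$ triangles, and any two sides belong to at most two common triangles.

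A \emph{packing} is a set of allowed polygons with no side in common, and it is \emph{complete} if it uses every side. The \emph{link} of $v$ in a packing is the multigraph on $V\setminus\{v\}$ that has an edge $xy$, called a \emph{corner}, for each polygon with consecutive vertices $x,v,y$. If a directed polygon contains $x\to v\to y$, we direct its corner from $x$ to $y$. A link has maximum degree at most two, and in a complete packing it is a disjoint union of cycles, possibly of length two.

\begin{lemma}
\label{lem:glue}
Suppose that a complete packing consists of one $(t+3)$-gon together with triangles, and that its links have $\ell$ cycles in total. Then its polygons form a closed surface of Euler characteristic $\chi+\ell-n$, which is orientable in the oriented case. If every link is a single cycle, they are the faces of a cellular embedding of $K_n$.
\end{lemma}

\begin{proof}
Take a disk for each polygon and identify the two sides of each edge. This gives a closed surface with one vertex for each link cycle, $m$ edges, and $(2m-t)/3$ faces. Its Euler characteristic is $\ell-(m+t)/3=\chi+\ell-n$. Directed polygons traverse each edge once in each direction, and so orient the surface. If every link is a single cycle then each element of $V$ gives just one vertex, and the embedded graph is $K_n$.\qed
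\end{proof}

\section{The upper bound}

The next lemma adapts the entropy argument of Linial and Luria~\cite{LL}.

\begin{lemma}
\label{lem:entropy}
Any set of sides has at most $(\kappa n/e^2)^{n^2/3}e^{O(n^{3/2})}$ partitions into triangles.
\end{lemma}

\begin{proof}
Let $X$ be a uniformly random partition, and let $X_a$ be its triangle containing side $a$. Give the sides independent uniform priorities in $[0,1]$, and reveal the triangles $X_a$ in decreasing order of the priority of $a$. If $X_a$ is already known when we reach $a$, let $N_a=1$. Otherwise let $N_a$ count the triangles that contain $a$ and share no side with a revealed triangle. By the chain rule, the entropy of $X$ is at most $\sum_a\mathbb E\log N_a$.

Fix $X$ and the priority $\tau$ of $a$. With probability $\tau^2$, side $a$ comes first in $X_a$; condition on this event. At most eight triangles containing $a$ have the same vertex set as a triangle of $X$. For any other triangle containing $a$, its remaining sides lie in two distinct triangles of $X\setminus\{X_a\}$. It is counted in $N_a$ only if all six sides of these two triangles come after $a$, which has probability $\tau^6$. By Jensen's inequality,
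\begin{align*}
\mathbb E\log N_a&\le\int_0^1\tau^2\log(8+\kappa n\tau^6)\,d\tau
=\frac13\int_0^1\log(8+\kappa ny^2)\,dy\\
&=\frac13\log\frac{\kappa n}{e^2}+O(n^{-1/2}).
\end{align*}
There are fewer than $n^2$ sides, and the result follows.\qed
\end{proof}

\begin{theorem}
\label{thm:upper}
We have
\[
M^+(n)\le(n/e^2)^{n^2/3}e^{O(n^{3/2})},\qquad
M^-(n)\le(\sqrt2\,n/e^2)^{n^2/3}e^{O(n^{3/2})}.
\]
\end{theorem}

\begin{proof}
Because $t\le5$, the nontriangular faces have total length at most $20$. There are therefore $n^{O(1)}$ ways to choose these faces and the sides they occupy. Once an orientable embedding is oriented, its other faces partition the remaining sides into directed triangles, and Lemma~\ref{lem:entropy} gives the first bound.

In the unoriented case, an edge between two triangular faces may give its two sides to them in either order. Each embedding thus gives at least $2^{m-20}$ partitions. The second bound follows from Lemma~\ref{lem:entropy} and the identity
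\begin{equation}
\label{eq:sqrt}
2^{-n^2/2}(4n/e^2)^{n^2/3}=(\sqrt2\,n/e^2)^{n^2/3}.
\end{equation}
\qed
\end{proof}

\section{The reserve}

We next set aside a sparse set of sides that will let us complete a packing, without any regard for its links. An \emph{oriented graph} is a directed graph with no loops or opposite arcs. Call an oriented graph on $V$ \emph{$(\rho,h)$-typical} if, for all disjoint $I,J\subseteq V$ with $1\le|I|+|J|\le h$, the number of vertices that are out-neighbors of every member of $I$ and in-neighbors of every member of $J$ is $(1\pm\rho^h)\rho^{|I|+|J|}n$. The following is the case of directed triangles in Keevash's decomposition theorem for typical directed graphs, with its constants merged into one.

\begin{theorem}[Keevash~\cite{Kee19}]
\label{thm:keevash}
There is an integer $h\ge2$ for which the following holds whenever $n$ is sufficiently large and $n^{-1/h}\le\rho\le1/h$. If a $(\rho,h)$-typical oriented graph on $n$ vertices is balanced, and its number of arcs is divisible by three, then its arcs can be partitioned into directed triangles.
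\end{theorem}

Fix this $h$, and from now on let $\rho=n^{-1/(400h)}$, so that $\rho^{4h}=n^{-0.01}$. Call a set of sides \emph{even} if it is balanced (in the oriented case) or has an even number of members at each vertex (in the unoriented case).

\begin{lemma}
\label{lem:reserve}
There is a balanced oriented graph $R$, with $(2+o(1))\rho n$ arcs at each vertex, that has the following property. Let $W$ be an even set of sides, disjoint from $R$, with at most $4n^{0.99}$ members at each vertex and with $|R|+|W|$ divisible by three. Then $R\cup W$ can be partitioned into triangles, each having at least two sides in $R$.
\end{lemma}

\begin{proof}
Identify $V$ with $\mathbb Z_n$. Independently for each pair $\{s,-s\}$ with $s\ne-s$, select $s$ with probability $\rho$, select $-s$ with probability $\rho$, and otherwise select neither. Let $R$ consist of the arcs $v\to v+s$ for all $v$ and all selected $s$. This is a balanced oriented graph.

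Fix disjoint $I,J$ with $|I|+|J|=k\le h$. For all but $O(1)$ vertices $w$, the differences between $w$ and the members of $I\cup J$ lie in $k$ distinct pairs, so $w$ is a common neighbor of the required kind with probability $\rho^k$. Each random selection affects at most $2k$ vertices $w$. By the bounded differences inequality~\cite{McD} and a union bound, we may choose $R$ so that every such common neighborhood has size $\rho^kn\pm n^{2/3}$.

Now let $W$ be given. In the unoriented case, assign new directions to its members to make it balanced; this is possible because its degrees are even. For each member of $W$ in turn, directed from $u$ to $v$, form a triangle with two unused arcs $v\to x$ and $x\to u$ of $R$. Among the eligible vertices $x$, take one that has been taken least often. While every vertex has lost at most $\rho^2n/5$ arcs, there are at least $\rho^2n/2$ eligible vertices. Since $|W|\le2n^{1.99}$, no vertex is taken more than $4n^{0.99}/\rho^2+1$ times. Each vertex therefore loses only $O(\rho^{4h-2}n)=o(\rho^{2h}n)$ arcs, and the process finishes.

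The unused part of $R$ is $(\rho,h)$-typical, because both these losses and $n^{2/3}$ are $o(\rho^{2h}n)$. It is balanced because $W$ is, and its size $|R|-2|W|$ is divisible by three. Theorem~\ref{thm:keevash} partitions it into triangles.\qed
\end{proof}

\section{Switches and registers}

We have no control over the link cycles made by Lemma~\ref{lem:reserve}, except that they pass through edges of $R$. We now build a packing $A$, attached to the other side of each of these edges, that can merge any such cycles. It has three kinds of parts.

A \emph{switch} has six distinct vertices $x_0,x_1,y_0,y_1,z_0,z_1$. Associate the directed triangle $x_i\to y_j\to z_k\to x_i$ with the vertex $(i,j,k)$ of the unit cube. The twelve sides of these triangles correspond to the twelve edges of the cube. Hence the four triangles with $i+j+k$ even use exactly the same sides as the four with $i+j+k$ odd. (In design theory this is a Pasch trade.) We place the even triangles in $A$, and to \emph{flip} the switch is to replace them by the odd ones. At each of its vertices the switch has two corners $a\to b$ and $a'\to b'$, and a flip changes them to $a\to b'$ and $a'\to b$.

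A \emph{flap} on a side $u\to v$ is a directed triangle $v\to u\to w\to v$, whose third vertex $w$ is its \emph{tip}. We will put a flap on every side that belongs to $R$ or to a switch. Each corner $a\to b$ of a switch then extends in its link to a path $w\to a\to b\to w'$ between two tips, which we call a \emph{strand}. A switch has two strands at each of its vertices, and a flip exchanges their second halves.

A \emph{connector} at $v$ joins a path in the link of $v$ that ends at a tip $y$ to one that starts at a tip $x$. It consists of the triangles $y\to v\to z\to y$ and $z\to v\to x\to z$, for some \emph{middle} vertex $z$. These use the sides of $vy$ and $vx$ that the flaps left free, and add the corners $y\to z\to x$.

We assemble the parts as follows.
\begin{enumerate}
\item For each vertex $v$, let $r_1,\dots,r_d$ be its neighbors in $R$, in either direction. Create switches $S_1,\dots,S_{d-1}$ containing $v$. We say that these are \emph{rooted} at $v$.

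\item For each $v<n$, create a \emph{parity gadget} of seven unrooted switches, numbered $1$ to $7$. For each pair $\{i,j\}\ne\{1,2\}$ of these numbers, one vertex is shared by switches $i$ and $j$. The sixth vertex of switch $1$ is $v$, and the sixth vertex of switch $2$ is $v+1$. These $22$ vertices are distinct, so the seven switches have no edge in common.

\item Put a flap on every side of $R$ and of every switch. Also add one directed $(t+3)$-gon.

\item For each $v$ and each neighbor $r_i$, use connectors to form a path in the link of $v$, the $i$th \emph{chain}. It contains the corner of the flap on edge $vr_i$, the second strand of $S_{i-1}$ if $i>1$, and the first strand of $S_i$ if $i<d$. The flap's corner joins $r_i$ to a tip. We put it first if it is directed toward the tip, and last otherwise.

\item For each $v$, list the switches that contain $v$ but are not rooted at $v$. Use connectors to join one strand from each of them, in the listed order, and to join their other strands in the same order. The two resulting paths are the \emph{register} of $v$.

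\item In the unoriented case only, let $y$ and $y'$ be the final tips of the two register paths of vertex $n$. Join them by triangles on $\{y,n,z\}$ and $\{z,n,y'\}$, for a middle vertex $z$, using free sides.
\end{enumerate}

\begin{lemma}
\label{lem:build}
The vertices in this construction can be chosen so that $A$ is a packing that avoids the sides in $R$, uses $O(\rho n)$ sides at each vertex, and has no cycle in any link. Moreover, the chains and register paths in each link are vertex-disjoint.
\end{lemma}

\begin{proof}
Choose the unspecified vertices one at a time. There are $O(\rho n^2)$ choices to make. Each chosen vertex must differ from a bounded number of others, and must be joined to at most eight distinct vertices that are already in place. We require these joining edges to be new, meaning that they underlie no arc of $R$ and have not occurred earlier in the construction. While every vertex meets at most $n/20$ old edges, at least $n/2$ vertices are eligible. We take one that has been chosen least often, so no vertex is chosen more than $O(\rho n)$ times.

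A switch containing $v$ accounts for $O(1)$ edges at $v$, including those of its flaps and of the connectors on its strands. The same holds for an arc of $R$ at $v$, and for each use of $v$ as a tip, a middle vertex, or a vertex of the extra polygon. Every vertex therefore meets only $O(\rho n)$ old edges, and the process finishes. An edge is used again only when a flap or a connector (including the pair of triangles in step~6) takes its free side, so $A$ is a packing that avoids $R$.

Different uses of $v$ involve different edges at $v$, so they give disjoint parts of its link. These parts are the chains, the two register paths (joined into one path by step~6 when it applies), a path of at most three corners for each use as a tip, a path of two corners for each use as a middle vertex, and possibly one corner of the extra polygon. None of them is a cycle.\qed
\end{proof}

\begin{lemma}
\label{lem:merge}
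Let $P$ be a complete packing obtained by adding triangles to $A$. Suppose that, for every $v$, every cycle in the link of $v$ contains a neighbor of $v$ in $R$. Then we can flip some of the switches so that every link becomes a single cycle.
\end{lemma}

\begin{proof}
First consider one vertex $v$ by itself. Each chain lies on a cycle of its link, and each cycle contains some $r_i$ and therefore a chain. For $i=1,\dots,d-1$, flip $S_i$ if its two corners at $v$ currently lie on different cycles. Such a flip merges those cycles, so after step $i$ the vertices of the first $i+1$ chains lie on one cycle. At the end the link is a single cycle $C_v$.

Find these flips separately for every $v$, always starting from $P$, and then perform all of them. The link of $v$ now differs from $C_v$ only by flips in its register. Each of these crosses the two register paths at one position. The register thus still consists of two paths on the same set of vertices, and the pairing of their ends depends only on the parity of the number of flips. Say that $v$ is \emph{crossed} if this number is odd. If $v$ is not crossed, its link is a single cycle.

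For $v=1,\dots,n-1$ in turn, if $v$ is crossed, flip all seven switches of its parity gadget. This makes one flip in each of the registers of $v$ and $v+1$, and zero or two in every other register. At the end only vertex $n$ can be crossed.

In the unoriented case, step~6 has joined the final ends of the register paths of $n$. In either state they form one path between their two initial ends, so the link of $n$ is also a single cycle. In the oriented case, reconnecting two subpaths of $C_n$ gives at most two cycles. If there were two, Lemma~\ref{lem:glue} would give a closed orientable surface with the odd Euler characteristic $\chi+1$, which is impossible.\qed
\end{proof}

\section{Random packings}

Fix $R$ and $A$, let $F$ be the set of sides used by neither, and let $N=|F|$. Then $F$ is even, it omits $O(\rho n)$ sides at each vertex, and $N=n^2-O(\rho n^2)$. We need to cover all but a fraction of $F$ much smaller than $\rho$, so we first correct its irregularity. The idea of doing so by reweighting triangles comes from Glock, K\"uhn, Lo, and Osthus~\cite{GKLO}.

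\begin{lemma}
\label{lem:regular}
There are a number $D=(1+O(\rho))\kappa n$ and a set $H$ of triangles with sides in $F$, such that each side in $F$ belongs to $(1\pm n^{-1/3})D$ triangles of $H$.
\end{lemma}

\begin{proof}
Given weights on the triangles within $F$, the \emph{load} of a side is the total weight of the triangles containing it. Let $g$ be a real function on $F$, extended by zero to the other sides, with maximum absolute value $\|g\|$. In the oriented case assume that $g$ is a circulation: its sums over the sides entering and leaving any vertex agree. Define
\[
s(v)=\frac1{2n}\sum_{a\text{ at }v}g(a),\qquad \bar s=\frac1n\sum_v s(v),
\]
and, for any triangle $T$ of $K_n$,
\[
w_g(T)=\frac1{\kappa n}\Bigl(\sum_{\text{sides }a\text{ of }T}g(a)-\sum_{\text{vertices }v\text{ of }T}s(v)+\bar s\Bigr).
\]
Then $|w_g(T)|\le7\|g\|/n$. Sum $w_g$ over all triangles containing a side $a\in F$ of an edge $uv$. Up to errors $O(\|g\|/n)$, side $a$ contributes $g(a)$, and the other sides contribute $s(u)+s(v)$; in the oriented case this uses the circulation property. The vertices contribute $-s(u)-s(v)-\bar s$, and the last term contributes $\bar s$. Only $O(\rho n)$ of these triangles have a side outside $F$. Thus, restricted to triangles within $F$, the weights $w_g$ give each $a\in F$ the load $g(a)+O(\rho\|g\|)$.

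Start with weight $1/(\kappa n)$ on every triangle within $F$. Repeatedly let $g$ be one minus the current load, and add $w_g$ to the weights. In the oriented case $g$ is always a circulation, because $F$ is balanced and all triangles are directed. Initially $\|g\|=O(\rho)$, and each repetition at least halves it. The weights therefore converge to values $(1+O(\rho))/(\kappa n)$ that give every side load one.

Let $D$ be the reciprocal of the largest weight, and put each triangle into $H$ independently with probability $D$ times its weight. Each side has expected degree $D$, and Chernoff's inequality with a union bound completes the proof.\qed
\end{proof}

The analysis in the next lemma is a standard one for random greedy matchings; see, e.g.,~\cite{BB}. It uses Freedman's inequality~\cite{Fre}: if a martingale starts at zero, has steps of size at most $b$, and has total conditional variance at most $\sigma^2$, then it ever reaches absolute value $\lambda$ with probability at most $2\exp(-\lambda^2/(2\sigma^2+2b\lambda))$.

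\begin{lemma}
\label{lem:bulk}
There are at least $(\kappa n/e^2)^{n^2/3}e^{-O(\rho n^2\log n)}$ packings $B$ of triangles within $F$ such that no link of $A\cup B$ contains a cycle, and $B$ leaves at most $4n^{0.99}$ sides of $F$ uncovered at each vertex.
\end{lemma}

\begin{proof}
Repeatedly choose a uniformly random triangle of $H$ whose sides are all uncovered, aiming for $k=\lfloor(1-n^{-0.01})N/3\rfloor$ steps. After $i$ steps, the uncovered fraction of $F$ is $p=p_i=1-3i/N\ge n^{-0.01}$. Put $\delta=\delta_i=n^{-1/4}p^{-20}$, so that $\delta\le n^{-0.05}$.

For each side $a\in F$, covered or not, let $Y_a$ count the triangles of $H$ containing $a$ whose other two sides are uncovered. For each vertex $v$, let $Y_v$ count the uncovered sides of $F$ at $v$, and let $f_v=\Theta(n)$ be its initial value. Each of these counts changes by at most six in a step. We track the ratios
\[
Z_a=\frac{Y_a}{Dp^2},\qquad Z_v=\frac{Y_v}{f_vp},
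\]
and stop early if any of them leaves the interval $1\pm\delta$.

Before stopping, there are $(1\pm\delta)NDp^3/3$ available triangles. Write $\theta=3/(Np)$, so that the next step multiplies $p$ by $1-\theta$. That step covers a given uncovered side with probability $(1\pm3\delta)\theta$. Since two sides lie in at most two common triangles, it covers at least one of two given uncovered sides with probability $(1\pm4\delta)2\theta$. Taking $j=2$ for $Z_a$ and $j=1$ for $Z_v$, the expected next value of a ratio $Z$ is therefore
\[
Z\,\frac{1-(1\pm4\delta)j\theta}{(1-\theta)^j}=Z\pm10\delta\theta .
\]
Over the first $i$ steps, these expected changes have total absolute value at most
\[
10n^{-1/4}\int_{p_i}^1q^{-21}\,dq\le\delta_i/2.
\]
Subtracting them and the initial value from $Z$ leaves a martingale. Its steps have size $O(1/(np^2))=O(n^{-0.98})$ and conditional variance $O(\theta/(np^2))$, so its total conditional variance is $O(n^{-0.97})$. By Freedman's inequality it reaches absolute value $n^{-1/4}/4$ with probability $\exp(-\Omega(n^{0.47}))$. The initial error in $Z$ is at most $n^{-1/3}$. By a union bound, with probability $1-o(1)$ all ratios stay within their intervals for all $k$ steps.

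Call a triangle \emph{closing} if, when added to $A$ and the previously chosen triangles, it completes a cycle in some link. At any time, at most $16n$ available closing triangles contain a given vertex $u$. Indeed, we can choose a second vertex $v$ so that the cycle lies in the link of $u$ or of $v$. For each of these two possibilities the third vertex is determined, as the other end of a path in that link, and there are at most eight choices of sides. Each step thus chooses such a triangle with conditional probability $O(n^{-1.97})$. The probability that this happens at least $r=\lceil\sqrt n\rceil$ times is at most $\binom{n^2}{r}O(n^{-1.97})^r=o(1/n)$.

Hence with probability at least $1/2$ the run is \emph{successful}: all ratios stay within their intervals, and each vertex belongs to at most $\sqrt n$ chosen closing triangles. Any one successful run has probability at most $\prod_{i<k}((1-\delta_i)NDp_i^3/3)^{-1}$. A set of triangles comes from at most $k!\le\prod_{i<k}(Np_i/3)$ runs. Also $\sum_{i<k}\log p_i\ge(N/3)\int_0^1\log q\,dq=-N/3$. The number of sets obtained from successful runs is consequently at least
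\begin{align*}
\frac12\prod_{i<k}(1-\delta_i)Dp_i^2
&\ge\frac12(1-n^{-0.05})^kD^ke^{-2N/3}\\
&\ge(\kappa n/e^2)^{n^2/3}e^{-O(\rho n^2\log n)}.
\end{align*}

For each of these sets, fix a successful run producing it and delete the closing triangles to obtain $B$. The links of $A$ have no cycles, and the last corner of every later cycle has been deleted, so the links of $A\cup B$ have no cycles. At most $3n^{0.99}+2\sqrt n\le4n^{0.99}$ sides of $F$ remain uncovered at each vertex. Finally, at most $n^{3/2}$ triangles were deleted, so each $B$ arises from only $e^{O(n^{3/2}\log n)}$ sets.\qed
\end{proof}

\section{The number of embeddings}

\begin{theorem}
\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $n$,
\begin{align*}
\log M^+(n)&=\frac{n^2}3\log\frac n{e^2}+O(n^{2-c}),\\
\log M^-(n)&=\frac{n^2}3\log\frac{\sqrt2\,n}{e^2}+O(n^{2-c}).
\end{align*}
\end{theorem}

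\begin{proof}
The upper bounds are Theorem~\ref{thm:upper}. For the lower bounds, take any packing $B$ from Lemma~\ref{lem:bulk}, and let $W$ be the set of sides of $F$ that it leaves uncovered. Then $W$ is even. The packing $A\cup B$ consists of one $(t+3)$-gon together with triangles, so $|R|+|W|\equiv2m-t\equiv0\pmod3$. By Lemma~\ref{lem:reserve} we can complete $A\cup B$ by adding triangles that each have at least two sides in $R$.

The links of $A\cup B$ have no cycles, so every cycle in the completed link of a vertex $v$ contains a corner of an added triangle. At least one of that triangle's two sides at $v$ belongs to $R$, so the cycle contains a neighbor of $v$ in $R$. Lemma~\ref{lem:merge} now gives a complete packing in which every link is a single cycle. By Lemma~\ref{lem:glue}, it is an embedding of $K_n$ with Euler characteristic $\chi$.

The flips change only triangles of $A$, so this packing consists of $B$ and $O(\rho n^2)$ other polygons. It can therefore arise from at most $e^{O(\rho n^2\log n)}$ choices of $B$, and we obtain at least
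\[
(\kappa n/e^2)^{n^2/3}e^{-O(\rho n^2\log n)}
\]
distinct packings. In the oriented case, each embedding comes from at most two of them, one for each orientation. This proves the first formula, with any $c<1/(400h)$.

In the unoriented case, each embedding comes from at most $2^m$ packings. By~\eqref{eq:sqrt}, we obtain at least $(\sqrt2\,n/e^2)^{n^2/3}e^{-O(\rho n^2\log n)}$ embeddings. If one of them is orientable, its genus is the integer $\lceil(n-3)(n-4)/6\rceil/2$, which must then equal $\lceil(n-3)(n-4)/12\rceil$. There are at most $M^+(n)$ such embeddings, a vanishing fraction of the total by Theorem~\ref{thm:upper}. All the others are counted by $M^-(n)$.\qed
\end{proof}

Dividing the two estimates gives the following.

\begin{corollary}
For $n\equiv0,3,4,7\pmod{12}$, a uniformly random triangular embedding of $K_n$ is orientable with probability $2^{-n^2/6+O(n^{2-c})}$.
\end{corollary}

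\begin{corollary}
Among the embeddings counted by $M^+(n)$, or by $M^-(n)$, the fraction with a nontrivial automorphism is at most $n^{-(1/6-o(1))n^2}$.
\end{corollary}

\begin{proof}
Let $\pi$ be a nontrivial automorphism. It cannot fix all three vertices of a triangular face, for it would then fix two consecutive vertices of a link, and hence the whole link. A triangular face preserved by $\pi$ thus contains a 2-cycle or a 3-cycle of $\pi$, and there are $O(n)$ such faces. It follows that the triangular faces form at most $n^2/6+O(n)$ orbits.

To specify the embedding, name $\pi$ and the nontriangular faces. Then repeatedly take the first edge that still lacks a face, name the third vertex of such a face, and add its orbit. This leaves at most $n^{n^2/6+O(n)}$ possibilities, and Theorem~\ref{thm:main} gives the result.\qed
\end{proof}

\section{Conclusions}

We have found the logarithm of the number of minimum-genus embeddings of $K_n$ up to an error of $O(n^{2-c})$. To this accuracy, forbidding pinch points costs nothing. Several questions remain.

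\begin{itemize}
\item Our error term is too large to detect the actual cost of forbidding pinches. What is the probability that a uniformly random system of triangles covering every pair twice is a surface?

\item The triangular embeddings of $K_{n,n,n}$ correspond to $xyz$ graphs in the $n\times n\times n$ grid with two points on every grid line and one cycle in every grid plane. In that setting our switch has two vertices in each part, so it preserves three parities rather than one. Can it be supplemented by other switches to count these embeddings?

\item We were free to choose every face of our embeddings. Does every sufficiently large Steiner triple system occur as one color class of a triangular embedding with two-colored faces?

\item The constant $c$ is very small, because it depends on Theorem~\ref{thm:keevash}. We use that theorem only to obtain the reserve of Lemma~\ref{lem:reserve}. Is there a simple explicit reserve that gives a substantially better error term?
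\end{itemize}

\end{document}
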